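\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\CR}{\mathscr{R}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Drig}{\mathbf{D}^\dagger_{\mathrm{rig}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{Beilinson--Kato elements and the arithmetic zeros of $p$-adic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $p$-adic $L$-function of a $p$-stabilized newform of any weight $\geq 2$ and any slope vanishes at only finitely many locally algebraic characters. We also determine its size at these characters up to a bounded factor, uniformly in the Tate twist. At a $\theta$-critical point the result holds for Bella\"iche's improved $p$-adic $L$-function. The main step is a local theorem on Iwasawa cohomology classes, proved with a Wronskian and applied to the Beilinson--Kato element.
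\end{abstract}

\subjclass[2010]{11F67 (primary); 11F80, 11R23 (secondary)}
\keywords{Beilinson--Kato elements, $p$-adic $L$-functions, $(\varphi,\Gamma)$-modules, non-vanishing}
\maketitle

\section{Introduction}

Fix a prime $p\geq 5$ and embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and $\mathbb C_p$. A cuspidal eigenform $f$ of weight $k+2\geq 2$ and finite slope has a $p$-adic $L$-function, constructed by Amice--V\'elu \cite{AV} and Vi\v sik \cite{Vi} in slope $<k+1$, and by Pollack--Stevens \cite{PS} and Bella\"iche \cite{Bel} in slope $k+1$. Kato \cite{Ka} and Benois--B\"uy\"ukboduk \cite{BB} obtain these functions from Beilinson--Kato elements.

Consider their values at the characters $\rho\chi^j$, where $\rho$ has finite order, $\chi$ is the cyclotomic character and $j\in\ZZ$. For $0\leq j\leq k$ these values are governed by complex $L$-values, almost all of which are nonzero by the theorems of Rohrlich and Jacquet--Shalika. For other $j$ they are $p$-adic regulators of Beilinson--Kato elements (see for example \cite{BD}), and complex analysis does not show that they are nonzero. In slope $0$, the Weierstrass preparation theorem leaves only finitely many possible exceptions. In positive slope that argument fails, since an unbounded function has infinitely many zeros. The purpose of this article is to prove the same finiteness in every weight and every slope.

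\subsection{Set up}
Let $v$ be the valuation on $\mathbb C_p$ with $v(p)=1$. Let $E/\Qp$ be a sufficiently large finite extension, with uniformizer $\varpi$. We use $\chi$ to identify $\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)$ with $\Zp^\times=\Delta\times(1+p\Zp)$. We write $\langle\chi\rangle$ for the projection to the second factor and put $\gamma=\exp(p)$.

An \emph{arithmetic character} is a character $\rho\langle\chi\rangle^j$ with $\rho$ of finite order and $j\in\ZZ$. These are exactly the characters considered above. The conductor of $\rho$ is denoted by $p^{m(\rho)}$. The characters of $\Gamma$ with a given restriction $\delta$ to $\Delta$ form the \emph{component} $\delta$. An $E$-valued distribution $\mu$ on $\Zp^\times$ has \emph{order $\leq\nu$} if there is a constant $c$ such that
\begin{equation}\label{eq:order}
v\Big(\int_{a+p^M\Zp}(x-a)^l\,d\mu\Big)\geq M(l-\nu)-c
\qquad (a\in\Zp^\times,\ M\geq1,\ l\geq0).
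\end{equation}

Let $p\nmid N$. Let $f\in S_{k+2}(\Gamma_1(N)\cap\Gamma_0(p))$ be a newform of level $Np$, or a $p$-stabilization of a newform of level $N$. Write $f_0$ for the newform and $\alpha$ for the $U_p$-eigenvalue of $f$. For $\rho\neq1$ of finite order, put
\[
\vartheta(\rho)=\frac{p^{m(\rho)}}{\tau(\rho^{-1})}\cdot\frac{L(f_0,\rho^{-1},1)}{\Omega^{\pm}},
\]
where $\tau$ is the Gauss sum and $\Omega^\pm$ is a Shimura period of the appropriate sign (including the factor $2\pi i$).

If $f$ is not $\theta$-critical, $L_p(f)$ denotes its $p$-adic $L$-function. If $f$ is $\theta$-critical, $L_p(f)$ denotes the last of the secondary $p$-adic $L$-functions of \cite{Bel}, called the improved $p$-adic $L$-function in \cite{BB}. In every case $L_p(f)$ comes from a generalized $U_p$-eigensymbol of eigenvalue $\alpha$. Hence it has order $\leq v(\alpha)$. For a suitable normalization it satisfies
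\begin{equation}\label{eq:interp}
\alpha^{m(\rho)}L_p(f,\rho)=\vartheta(\rho)\qquad(\rho\neq1).
\end{equation}

\subsection{Main results}

\begin{thmx}\label{thmA}
There is a constant $C$, depending on $f$ and $p$, with the following properties.
\begin{itemize}
\item[i)] If $m(\rho)\geq C$, then $|v(\vartheta(\rho))|\leq C$.
\item[ii)] If $m(\rho)\geq C$, then for every $j\in\ZZ$,
\[
\big|\,v\big(L_p(f,\rho\langle\chi\rangle^j)\big)+m(\rho)\,v(\alpha)\,\big|\leq C.
\]
\item[iii)] The function $L_p(f)$ vanishes at only finitely many arithmetic characters.
\end{itemize}
\end{thmx}

No hypothesis is made on the size of the weight, on the slope or on the residual representation. The main ingredient is a local statement which holds in any dimension.

Let $\CR$ be the Robba ring over $E$, and let $\CR^+\subset\CR$ be the ring of functions on the open unit disk. For $\alpha\in E^\times$ with $v(\alpha)>0$, let $\CR e_\alpha$ be the $(\varphi,\Gamma)$-module in which $\Gamma$ fixes $e_\alpha$ and $\varphi(e_\alpha)=\alpha^{-1}e_\alpha$. Suppose that $V$ is an $E$-linear representation of $G_{\Qp}$ with a surjection of $(\varphi,\Gamma)$-modules
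\[
\pr:\Drig(V)\longrightarrow\CR e_\alpha .
\]
A class $z\in H^1_\Iw(\Qp,V)=\bD(V)^{\psi=1}$ then defines a distribution $L(z)$ on $\Zp^\times$, whose Amice transform is the coefficient of $e_\alpha$ in $\pr((1-\varphi)z)$; see \S\ref{subsec:L}.

\begin{thmx}\label{thmB}
Assume that the restriction of $V$ to $\Gal(\overline{\mathbb Q}_p/\Qp^{\rm ab})$ is absolutely irreducible. Let $\delta$ be a component on which $L(z)$ is not identically zero. Then
\[
v\big(L(z)(\rho\langle\chi\rangle^j)\big)+m(\rho)\,v(\alpha)
\]
is bounded as $j$ runs through $\ZZ$ and $\rho$ through the finite order characters in $\delta$ of sufficiently large conductor. Moreover, $L(z)$ has only finitely many arithmetic zeros on $\delta$.
\end{thmx}

The representation $V$ need not be de Rham. Theorem~\ref{thmB} therefore also applies to non-classical specializations of the big Beilinson--Kato elements of \cite{BB} whenever its hypotheses hold.

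\begin{remark}
Part (i) of Theorem~\ref{thmA} is classical when $f_0$ is ordinary, and it follows from Pollack's work \cite{Po} when $a_p(f_0)=0$. Exact formulae for $v(\vartheta(\rho))$ in weight two are due to Kurihara \cite{Ku}, Perrin-Riou \cite{PR} and Sprung \cite{Sp}. In higher weight, these valuations have been studied by Pollack--Weston \cite{PW} and Lei--Loeffler--Zerbes \cite{LLZ} under restrictions on the weight, the slope or the residual representation; see also \cite{GL} for weights at most $p+1$. Our estimate is less precise than these formulae, but it needs no such restriction. Theorem~\ref{thmB} is related to Berger's theorem on universal norms \cite{Ber}, which concerns vanishing at all layers of the cyclotomic tower. Here we must exclude small values at an arbitrary infinite set of layers.
\end{remark}

\begin{remark}
Several tools are borrowed. The coordinates of \S\ref{subsec:coord} come from the description of $\bD^{\psi=0}$ as a module over a ring of functions of $\Gamma$ in \cite{CC1,Co3,KPX}. The limit in Lemma~\ref{lem:gauge} is modelled on Colmez's change of variables \cite{Co2}. The connection in Proposition~\ref{prop:wronskian} is a variant of the canonical connection on an \'etale $\varphi$-module \cite{Fo}, and Lemma~\ref{lem:descent} is a form of Frobenius descent \cite{CD}.
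\end{remark}

\subsubsection{What is not proved}
These results fall short of the conjectures of Jannsen and Greenberg that are invoked in \cite{BB}. We do not determine the finite exceptional set in Theorem~\ref{thmA}(iii). We do not show that $\theta$-critical cusp forms have complex multiplication, nor that the eigencurve has ramification index $2$ at such forms.

\subsubsection{Layout}
In \S\ref{sec:linalg} we prove a lower bound for certain Wronskians in an abstract setting. In \S\ref{sec:twists} we reduce the study of all Tate twists to the case $j=0$. We prove Theorem~\ref{thmB} in \S\ref{sec:local} and Theorem~\ref{thmA} in \S\ref{sec:global}.

\section{Linear algebra}\label{sec:linalg}

\subsection{Rings of Laurent series}
Let $\cO_\cE$ be the $p$-adic completion of $\cO_E((\pi))$, put $\cE=\cO_\cE[1/p]$, and let $v_0$ be the Gauss valuation. We regard series as functions of $Y=1+\pi$. Thus $\varphi(Y)=Y^p$, and $\partial=Y\,d/dY$ satisfies $\partial\varphi=p\varphi\partial$.

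For $0<s<1/(p-1)$, put
\[
v_s\Big(\sum a_i\pi^i\Big)=\inf_i\,(v(a_i)+is),\qquad
\cO_s=\Big\{\sum a_i\pi^i\in\cO_\cE:\ v(a_i)+is\to\infty\text{ as }i\to-\infty\Big\}.
\]
The ring $\cO_s$ is complete for $v_s$. Its elements converge at every $x$ with $0<v(x-1)\leq s$. The valuation of a matrix is the least valuation of an entry. We use three standard facts.
\begin{itemize}
\item[R1)] If $H\in\cO_{s'}$ and $s\leq s'$, then $v_s(H)\geq(s/s')v_{s'}(H)$ and $v_s(\partial H)\geq v_s(H)-s$.
\item[R2)] We have $v_{s/p}(\varphi H)=v_s(H)$. Every $H\in\cO_\cE$ is uniquely of the form $\sum_{b=0}^{p-1}Y^b\varphi(H_b)$, with $v_0(H)=\min_b v_0(H_b)$ and $H_0=\psi(H)$. If $H\in\cO_{s/p}$, then $H_b\in\cO_s$ and $v_s(H_b)\geq v_{s/p}(H)-s$.
\item[R3)] If $0\neq H\in\cO_s$, then $v(H(x))\to v_0(H)$ as $v(x-1)\to0$.
\end{itemize}
For a subspace $W\subset\cE^n$, we denote the $\cE$-span of $\varphi(W)$ by $\varphi^*W$.

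\subsection{Sequences of Frobenius matrices}\label{subsec:seq}
Fix $0<r<1/(p-1)$ and put $r_m=r/p^m$. Throughout \S\ref{sec:linalg} we are given matrices $Q$ and $Q_m$ (for $m\geq m_0$) in $\GL_n(\cO_{r_1})$ such that
\[
v_{r_1}(Q_m-Q)\longrightarrow\infty .
\]
We impose the following condition.
\begin{itemize}
\item[\bf Irr)] There is no sequence of nonzero proper subspaces $W_m\subset\cE^n$ such that $QW_m=\varphi^*W_{m+1}$ for all $m\geq m_0$.
\end{itemize}

\begin{lemma}\label{lem:product}
There is a constant $c\geq0$ such that every product
\[
B=\varphi^{m-1}(P_{m-1})\cdots\varphi^l(P_l),\qquad 0\leq l\leq m,\quad P_i\in\{Q,Q_{m_0},Q_{m_0+1},\dots\},
\]
satisfies $v_{r_m}(B^{\pm1})\geq-c$, and $v_{r_m}(\partial^aB)\geq l-c$ for $1\leq a<n$.
\end{lemma}

\begin{proof}
There is $c'\geq0$ with $v_{r_1}(\partial^a(P_i^{\pm1}))\geq-c'$ for every choice of $P_i$ and every $a<n$. By R1 and R2, for $i<m$ we have
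\[
v_{r_m}\big(\partial^a\varphi^i(P_i^{\pm1})\big)\geq ia-c'p^{\,i+1-m}.
\]
The Leibniz rule now gives the lemma with $c=2c'$.
\end{proof}

\begin{lemma}\label{lem:gauge}
There are matrices $g_m\in\GL_n(\cO_\cE)$ with $\varphi(g_{m+1})Q_m=Qg_m$. Consequently, there is no sequence of nonzero proper subspaces $W_m\subset\cE^n$ with $Q_mW_m=\varphi^*W_{m+1}$ for all $m\geq m_0$.
\end{lemma}

\begin{proof}
Put
\[
B_j=\varphi^{j-1}(Q)\cdots Q,\qquad B_{m,j}=\varphi^{j-1}(Q_{m+j-1})\cdots Q_m,\qquad g_{m,j}=B_j^{-1}B_{m,j}.
\]
Then
\[
g_{m,j+1}-g_{m,j}=B_j^{-1}\,\varphi^j(Q^{-1}Q_{m+j}-1)\,B_{m,j}.
\]
By Lemma~\ref{lem:product} and R1, the valuation $v_{r_{j+1}}$ of this difference is at least
\[
C_j=v_{r_1}(Q^{-1}Q_{m+j}-1)-2c,
\]
and $C_j\to\infty$. For fixed $I\geq0$, all its coefficients of index $\leq I$ therefore have valuation at least $C_j-Ir$. It follows that $g_{m,j}$ has a limit $g_m$ in the weak topology of $\cO_\cE$. The same argument applies to $g_{m,j}^{-1}$, so $g_m$ is invertible. Passing to the limit in $Qg_{m,j+1}=\varphi(g_{m+1,j})Q_m$ proves the first assertion.

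If subspaces $W_m$ as in the second assertion existed, the subspaces $g_mW_m$ would contradict {\bf Irr}.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $A\in M_n(\cO_\cE)$. Every subspace of $\cE^n$ stable under $\partial+p\varphi(A)$ has the form $\varphi^*W$, where $W$ is stable under $\partial+A$.
\end{lemma}

\begin{proof}
After permuting the coordinates, the subspace is the graph of a matrix $R$ with entries in $\cO_\cE$. In block notation, stability means that
\[
\partial R=p\big(R\varphi(A_{11})+R\varphi(A_{12})R-\varphi(A_{21})-\varphi(A_{22})R\big).
\]
Write $R=\varphi(R_0)+R'$ with $\psi(R')=0$, and apply $1-\varphi\psi$. The left side becomes $\partial R'$. This has valuation $v_0(R')$, because $\partial(Y^b\varphi H)=Y^b\varphi(bH+p\partial H)$. On the right side, the terms that do not involve $R'$ disappear, so the valuation is at least $1+v_0(R')$. Hence $R'=0$, and we take $W$ to be the graph of $R_0$.
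\end{proof}

\subsection{Wronskians}
Suppose that we are also given nonzero vectors $F_m\in\cO_{r_m}^n$ (for $m\geq m_0$) satisfying
\begin{equation}\label{eq:transition}
F_{m+1}=\varphi^m(Q_m)F_m .
\end{equation}
Put $w_m=\det(F_m,\partial F_m,\dots,\partial^{n-1}F_m)$.

\begin{proposition}\label{prop:wronskian}
There is a constant $C$ such that, for all large $m$ and all $x$ with $v(x-1)=r_m$,
\[
v\big((\partial^aF_m)(x)\big)\geq-C\quad(0\leq a<n),\qquad v(w_m(x))\leq C .
\]
\end{proposition}

\begin{proof}
a) We first show that $v_0(w_m)$ is finite and eventually constant. The equations
\[
A_m=Q_m^{-1}\partial Q_m+p\,Q_m^{-1}\varphi(A_{m+1})Q_m
\]
have a solution $A_m\in M_n(\cO_\cE)$, obtained by iteration as a $p$-adically convergent series. The connections $\nabla_m=\partial+p^m\varphi^m(A_m)$ then satisfy
\begin{equation}\label{eq:connection}
\nabla_{m+1}\circ\varphi^m(Q_m)=\varphi^m(Q_m)\circ\nabla_m .
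\end{equation}

Applying Lemma~\ref{lem:descent} $m$ times, we can write the span of all the vectors $\nabla_m^aF_m$ as $(\varphi^m)^*W_m$. By \eqref{eq:transition} and \eqref{eq:connection}, we have $Q_mW_m=\varphi^*W_{m+1}$. Since $F_m\neq0$, Lemma~\ref{lem:gauge} gives $W_m=\cE^n$. Thus $F_m$ is a cyclic vector, and
\[
\widetilde w_m=\det(F_m,\nabla_mF_m,\dots,\nabla_m^{n-1}F_m)\neq0 .
\]
As $\widetilde w_{m+1}=\varphi^m(\det Q_m)\widetilde w_m$, the number $\kappa=v_0(\widetilde w_m)$ does not depend on $m$. Moreover $w_m\equiv\widetilde w_m\pmod{p^m}$. Hence $v_0(w_m)=\kappa$ for $m>\kappa$.

b) Let $c$ be as in Lemma~\ref{lem:product}, and fix $l\geq m_0$ with
\[
l>\kappa+1+nc+n(c+1).
\]
By R1 and R3, for large $m$ we have $v_{r_m}(\partial^aF_l)\geq-1$ for $a<n$, and $v(w_l(x))\leq\kappa+1$ whenever $v(x-1)=r_m$.

Write $F_m=BF_l$, where $B=\varphi^{m-1}(Q_{m-1})\cdots\varphi^l(Q_l)$. Lemma~\ref{lem:product} gives
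\[
v_{r_m}(B\,\partial^aF_l)\geq-c-1,\qquad
v_{r_m}(\partial^aF_m-B\,\partial^aF_l)\geq l-c-1 .
\]
This proves the first inequality of the proposition. It also shows that
\[
v_{r_m}\big(w_m-\det(B)\,w_l\big)\geq l-n(c+1).
\]
On the other hand, $v_{r_m}(B^{-1})\geq-c$ implies
\[
v\big(\det B(x)\cdot w_l(x)\big)\leq nc+\kappa+1<l-n(c+1).
\]
Therefore $v(w_m(x))\leq nc+\kappa+1$.
\end{proof}

\section{Tate twists of distributions}\label{sec:twists}

Let $h\geq2$ be an integer such that
\begin{equation}\label{eq:h}
E\cap\Qp(\mu_{p^\infty})\subset\Qp(\mu_{p^h}),
\end{equation}
and put $K=E(\mu_{p^h})$. If $m(\rho)=m+h+1$, then $\rho(\gamma)$ is a primitive $p^{m+h}$-th root of unity.

\begin{lemma}\label{lem:orth}
There is a constant $c$ such that, for every $m\geq0$, every primitive $p^{m+h}$-th root of unity $x$ and all $g_0,\dots,g_{p^m-1}\in K$,
\[
\min_iv(g_i)\ \leq\ v\Big(\sum_ig_ix^i\Big)\ \leq\ \min_iv(g_i)+c .
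\]
\end{lemma}

\begin{proof}
The first inequality is clear. Put $K_0=\Qp(\mu_{p^h})$ and $L=K_0(x)$. The $x^i$ form a basis of $\cO_L$ over $\cO_{K_0}$. Hence the second inequality holds with $c=1$ when the $g_i$ lie in $K_0$.

By \eqref{eq:h}, the fields $K$ and $L$ are linearly disjoint over $K_0$. For $a\in K$ we therefore have
\[
\mathrm{Tr}_{KL/L}\Big(a\sum_i g_ix^i\Big)=\sum_i\mathrm{Tr}_{K/K_0}(ag_i)\,x^i .
\]
Let $a$ run through a fixed basis of $K/K_0$, apply the case already treated, and recover $g_i$ from its traces by means of the dual basis.
\end{proof}

\begin{proposition}\label{prop:twists}
Let $\mu$ be a distribution of order $\leq\nu$. Suppose that $v(\mu(\rho))+m(\rho)\nu$ is bounded for the finite order characters $\rho$ of large conductor in a component $\delta$. Then so is $v(\mu(\rho\langle\chi\rangle^j))+m(\rho)\nu$, uniformly in $j\in\ZZ$. Moreover, $\mu$ has only finitely many arithmetic zeros on $\delta$.
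\end{proposition}

\begin{proof}
Put $M=m(\rho)=m+h+1$ and $x=\rho(\gamma)$. The units modulo $p^M$ are represented by the elements
\[
a=\tau\gamma^{i+p^mb},\qquad \tau\in\Delta,\quad 0\leq i<p^m,\quad 0\leq b<p^h .
\]
Expand $\langle\chi\rangle^j$ on $a+p^M\Zp$ by the binomial series. Using \eqref{eq:order} and the congruence $\langle a\rangle^j\equiv\gamma^{ij}\pmod{p^m}$, we obtain
\[
v\Big(\mu(\rho\langle\chi\rangle^j)-\sum_{i}\gamma^{ij}g_ix^i\Big)\geq m-M\nu-c,
\]
where
\[
g_i=\sum_{\tau,b}\delta(\tau)\,x^{p^mb}\,\mu\big(\tau\gamma^{i+p^mb}+p^M\Zp\big)\in K .
\]
Neither $c$ nor the $g_i$ depend on $j$. For $j=0$ and $m$ large, the hypothesis and Lemma~\ref{lem:orth} show that $\min_iv(g_i)+M\nu$ is bounded. The numbers $\gamma^{ij}$ are units of $\Zp$, so a second application of the lemma proves the first assertion.

Only finitely many $\rho$ remain. For each of them, $\{\rho\langle\chi\rangle^j:j\in\Zp\}$ is a compact subset of the disk $\delta$. The function $\mu$ is analytic and nonzero on that disk, so it has finitely many zeros in this subset.
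\end{proof}

\section{$(\varphi,\Gamma)$-modules and abstract $p$-adic $L$-functions}\label{sec:local}

In this section $V$, $\pr$, $z$ and $\delta$ are as in Theorem~\ref{thmB}, and $n=\dim_EV$.

\subsection{Overconvergent bases}
After scaling $z$, we may assume that $z\in\bD(T)^{\psi=1}$ for a Galois stable lattice $T\subset V$. By \cite{CC1,CC2}, the module $\bD(T)$ has an overconvergent basis $e=(e_1,\dots,e_n)$, and $z$ is overconvergent. We can therefore choose $h\geq2$ satisfying \eqref{eq:h} so large that, with $r=1/(p^{h-1}(p-1))$, the following hold.
\begin{itemize}
\item We have $e=\varphi(e)Q$ with $Q\in\GL_n(\cO_r)$.
\item The matrix of $\sigma\in\Gamma$ lies in $\GL_n(\cO_r)$ and depends continuously on $\sigma$ for $v_r$.
\item The element $z$ lies in $\bD_r:=e\cdot\cO_r^n$.
\item The row vector $\lambda$ defined by $\pr(e)=\lambda e_\alpha$ converges and is nowhere zero on $0<v(\pi)\leq r$.
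\end{itemize}
The last condition uses the surjectivity of $\pr$. We give $\bD_r$ the valuation $v_r(eH)=v_r(H)$.

\begin{lemma}\label{lem:irr}
The matrix $Q$ satisfies {\bf Irr}.
\end{lemma}

\begin{proof}
A sequence $W_m$ as in {\bf Irr} gives subspaces $U_m=eW_m$ of $\bD(V)$ with $U_m=\cE\cdot\varphi(U_{m+1})$.

Let $\mathbf B$ be the completed maximal unramified extension of $\cE$, and let $d$ be the residue degree of $E$. Fontaine's isomorphism \cite{Fo} gives
\[
\bD(V)\otimes_\cE\mathbf B\simeq V\otimes_E\mathbf B,
\]
compatibly with $\varphi^d$ and with the action of $G'=\Gal(\overline{\mathbb Q}_p/\Qp^{\rm ab})$. The largest perfect subfield of $\mathbb F_p((\pi))^{\rm sep}$ is $\overline{\mathbb F}_p$. By successive approximation modulo powers of $\varpi$, it follows that $\bigcap_j\varphi^{dj}(\mathbf B)=\widehat E^{\rm ur}$.

In a basis of $V$, the reduced echelon matrix of $U_{m_0}\otimes\mathbf B$ is the image under $\varphi^{dj}$ of that of $U_{m_0+dj}\otimes\mathbf B$, for every $j$. Hence $U_{m_0}\otimes\mathbf B$ comes from a subspace of $V\otimes_E\widehat E^{\rm ur}$. That subspace is $G'$-stable, because $G'$ fixes $U_{m_0}$ pointwise. Since $G'$ acts trivially on $\widehat E^{\rm ur}$, this contradicts the hypothesis on $V$.
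\end{proof}

\subsection{Coordinates of an Iwasawa cohomology class}\label{subsec:coord}

\subsubsection{}
Write $\gamma_m=\gamma^{p^m}=1+p^{m+1}u_m$, so that $u_m\to1$. Consider the operator $t_m=Y^{u_m}\gamma_m$ on $\bD(T)$. It satisfies
\begin{equation}\label{eq:tm}
\gamma_m\big(Y\varphi^{m+1}(y)\big)=Y\varphi^{m+1}(t_my),\qquad
t_m^p\circ\varphi=\varphi\circ t_{m+1}.
\end{equation}
The second identity follows from the first, since $\gamma_{m+1}=\gamma_m^p$.

The matrix of $\gamma_m$ and the element $\gamma_m(\pi)/\pi$ tend to $1$ for $v_r$. Hence $t_m$ tends to multiplication by $Y$ in the operator norm of $\bD_r$. For large $m$ we can thus write $t_m-1=\pi(1+\varepsilon_m)$, where $\varepsilon_m$ raises $v_r$ by at least $c_m>0$ and $c_m\to\infty$. In particular, $t_m-1$ is invertible, and for all $i\in\ZZ$,
\[
v_r\big((t_m-1)^iy-\pi^iy\big)\geq v_r(y)+ir+c_m .
\]

For $H=\sum a_i\pi^i\in\cO_r$, put $H(t_m)=\sum a_i(t_m-1)^i$. This defines a second $\cO_r$-module structure on $\bD_r$. The map
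\[
\iota_m:\cO_r^n\longrightarrow\bD_r,\qquad \iota_m(H)=\sum_iH_i(t_m)e_i
\]
satisfies
\begin{equation}\label{eq:iota}
v_r(\iota_m(H)-eH)\geq v_r(H)+c_m ,
\end{equation}
so it is an isometric bijection.

The same construction applies to $e\cdot\cO_{r_1}^n$ with the basis $\varphi(e)$. We define $Q_m$ by
\[
e_j=\sum_i(Q_m)_{ij}(t_m)\,\varphi(e_i).
\]
The analogue of \eqref{eq:iota} gives $v_{r_1}(Q_m-Q)\to\infty$. In particular $Q_m\in\GL_n(\cO_{r_1})$ for all $m\geq m_0$, if $m_0$ is large. We are now in the situation of \S\ref{subsec:seq}.

\subsubsection{}
Let $S_m=\{\tau\gamma^i:\tau\in\Delta,\ 0\leq i<p^m\}$. There is a unique decomposition
\begin{equation}\label{eq:decomp}
(1-\varphi)z=\sum_{\sigma\in S_m}\sigma\big(Y\varphi^{m+1}(z_{\sigma,m})\big),
\qquad z_{\sigma,m}=\psi^{m+1}(Y^{-1}\sigma^{-1}z).
\end{equation}
Since $\psi(eH)=e\psi(QH)$, facts R1 and R2 show that $\psi$ preserves $\bD_r$ and that
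\[
v_r(\psi y)\geq \frac{v_r(y)+v_r(Q)}p-r .
\]
Thus the $z_{\sigma,m}$ form a bounded subset of $\bD_r$. The vectors $H_{\sigma,m}=\iota_m^{-1}(z_{\sigma,m})$ are then bounded in $\cO_r^n$. Define
\begin{equation}\label{eq:F}
F_m=\sum_{\tau\gamma^i\in S_m}\delta(\tau)\,Y^i\,\varphi^m(H_{\tau\gamma^i,m})\ \in\ \cO_{r_m}^n .
\end{equation}

\begin{lemma}\label{lem:transition}
We have $F_{m+1}=\varphi^m(Q_m)F_m$.
\end{lemma}

\begin{proof}
Write $Q_mH_{\sigma,m}=\sum_{b=0}^{p-1}Y^b\varphi(H_b)$. The definition of $Q_m$ and the second identity in \eqref{eq:tm} give
\[
z_{\sigma,m}=\sum_bt_m^b\,\varphi(\iota_{m+1}H_b).
\]
By the first identity,
\[
\sigma\big(Y\varphi^{m+1}(z_{\sigma,m})\big)=\sum_b\sigma\gamma_m^b\big(Y\varphi^{m+2}(\iota_{m+1}H_b)\big).
\]
Uniqueness in \eqref{eq:decomp} shows that $H_{\sigma\gamma_m^b,m+1}=H_b$. Substituting this into \eqref{eq:F} proves the lemma.
\end{proof}

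\subsection{The distribution $L(z)$}\label{subsec:L}
Write $\pr(z)=ge_\alpha$, so that $\psi(g)=\alpha^{-1}g$. The quotient $\CR/\CR^+$ is the space of locally analytic functions on $\Zp$, on which $\psi$ acts by $\phi(t)\mapsto\phi(pt)$; see \cite{Co4}. A continuous function with $\phi(t)=\alpha\phi(pt)$ is zero, because $v(\alpha)>0$. Hence $g\in\CR^+$, and $(1-\varphi\psi)g$ is the Amice transform of a distribution on $\Zp^\times$. This distribution is $L(z)$.

\begin{lemma}\label{lem:values}
The distribution $L(z)$ has order $\leq v(\alpha)$. Let $\rho$ be a character in $\delta$ with $m(\rho)=m+h+1$, and put $x=\rho(\gamma)$ and $\zeta=x^{p^m}$. Then
\[
\alpha^{m+1}L(z)(\rho)-\lambda(\zeta)F_m(x)\longrightarrow0\qquad(m\to\infty),
\]
uniformly in $\rho$. Furthermore, $F_m\neq0$.
\end{lemma}

\begin{proof}
Write $\pr(z_{\sigma,m})=g_{\sigma,m}e_\alpha$. The series $g_{\sigma,m}$ lie in $\CR^+$ and are bounded for $v_r$. We view them as distributions on $\Zp$. Their moments are uniformly bounded, since $v(i!)-ir$ is bounded below. Applying $\pr$ to \eqref{eq:decomp} gives
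\[
\int_{\sigma(1+p^{m+1}\Zp)}\phi\,dL(z)
=\alpha^{-m-1}\int_{\Zp}\phi\big(\sigma(1+p^{m+1}t)\big)\,dg_{\sigma,m}(t)
\]
for every locally analytic function $\phi$. This proves \eqref{eq:order} with $\nu=v(\alpha)$.

If $m\geq h$, then $\rho(1+p^{m+1}t)=\zeta^t$. Consequently
\[
\alpha^{m+1}L(z)(\rho)=\sum_{\sigma\in S_m}\rho(\sigma)\,g_{\sigma,m}(\zeta).
\]
Since $v(\zeta-1)=r$, the estimate \eqref{eq:iota} shows that $g_{\sigma,m}(\zeta)-\lambda(\zeta)H_{\sigma,m}(\zeta)$ tends to $0$ uniformly. The second assertion now follows from \eqref{eq:F}.

Finally, suppose that $F_m=0$. Then $\sum_\tau\delta(\tau)H_{\tau\gamma^i,m}=0$ for each $i$, and hence $\sum_\tau\delta(\tau)g_{\tau\gamma^i,m}=0$. By the integral formula, $L(z)$ vanishes identically on $\delta$, contrary to our hypothesis.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
Keep the notation of Lemma~\ref{lem:values}, and note that $v(x-1)=r_m$. Consider the series
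\[
G=\lambda(\zeta)F_m=\sum_{i=0}^{p^m-1}Y^i\varphi^m(G_i),\qquad
G_i=\lambda(\zeta)\sum_{\tau\in\Delta}\delta(\tau)H_{\tau\gamma^i,m}\ \in\ K\otimes_{\cO_E}\cO_r .
\]
Here $\lambda(\zeta)$ is a constant row vector, and $\varphi$ and $\partial$ act $K$-linearly. As $\zeta$ is a primitive $p^h$-th root of unity, $\lambda(\zeta)$ takes finitely many values, all of them nonzero. By Lemma~\ref{lem:values} and Proposition~\ref{prop:twists}, it suffices to show that $v(G(x))$ is bounded for large $m$. Below, the $C_i$ are constants independent of $m$ and $\rho$.

The $G_i$ are bounded for $v_r$. Hence $v(G(x))\geq-C_1$, and for $0\leq a<n$ we have
\[
v\Big((\partial^aG)(x)-\sum_ii^aG_i(\zeta)\,x^i\Big)\geq m-C_2 .
\]
Apply Lemma~\ref{lem:orth} to $G(x)=\sum_iG_i(\zeta)x^i$. It gives $v(G_i(\zeta))\geq v(G(x))-C_3$ for every $i$. Therefore
\begin{equation}\label{eq:small}
v\big((\partial^aG)(x)\big)\geq\min\{v(G(x)),\,m\}-C_4\qquad(0\leq a<n).
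\end{equation}

On the other hand,
\[
\big(G(x),\dots,(\partial^{n-1}G)(x)\big)=\lambda(\zeta)\cdot\big(F_m(x),\dots,(\partial^{n-1}F_m)(x)\big).
\]
By Lemmas~\ref{lem:irr}, \ref{lem:transition} and \ref{lem:values}, Proposition~\ref{prop:wronskian} applies to the vectors $F_m$. Together with Cramer's rule, it shows that the square matrix on the right has a uniformly bounded inverse. Thus $v((\partial^aG)(x))\leq C_5$ for some $a<n$.

Comparing with \eqref{eq:small}, we find $v(G(x))\leq C_4+C_5$ as soon as $m>C_4+C_5$. This proves Theorem~\ref{thmB}. \qed

\section{Beilinson--Kato elements and the proof of Theorem~\ref{thmA}}\label{sec:global}

In view of \eqref{eq:interp}, parts (ii) and (iii) follow from part (i) by applying Proposition~\ref{prop:twists} to $\mu=L_p(f)$ on each of the $p-1$ components. It remains to prove (i) on a fixed component $\delta$.

By the theorems of Rohrlich and Jacquet--Shalika (see \cite[Theorem~13.5]{Ka}), $L(f_0,\rho^{-1},k+1)$ is nonzero for all but finitely many $\rho$. If $v(\alpha)<k+1$, the interpolation formula therefore gives
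\begin{equation}\label{eq:rohrlich}
L_p(f,\rho\chi^k)\neq0\quad\text{for all but finitely many }\rho .
\end{equation}

\subsection{The case $v(\alpha)\in\{0,k+1\}$}
A $p$-new form has slope $k/2$. So if $v(\alpha)=k+1$, then $f$ is $p$-old and the other stabilization of $f_0$ has slope $0$. Since $\vartheta(\rho)$ depends only on $f_0$, we may assume that $v(\alpha)=0$. Then $L_p(f)$ is a bounded function on $\delta$, and it is nonzero by \eqref{eq:rohrlich}. Part (i) follows from R3.

\subsection{The case where $f$ is $p$-old and $a_p(f_0)=0$}
Here $v(\alpha)=(k+1)/2$. Use the coordinate $X=\eta(\gamma)$ on the characters $\eta$ in $\delta$. Pollack \cite{Po} proves that
\[
L_p(f)=L^+\log^++\alpha L^-\log^-,
\qquad
\log^\pm(X)=\prod_{j=0}^k\frac1p\prod_{\substack{l\geq1\\(-1)^l=\pm1}}\frac{\Phi_{p^l}(\gamma^{-j}X)}p ,
\]
where $L^\pm$ are bounded functions and $\Phi_{p^l}$ is the cyclotomic polynomial. Both $L^+$ and $L^-$ are nonzero, since otherwise \eqref{eq:rohrlich} would fail.

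Let $X$ be a root of unity of order $p^b$. One of the values $\log^\pm(X)$ is zero. In the other product, a factor with $l<b$ has valuation $p^{l-b}-1$, and a factor with $l>b$ is a unit. Its valuation is therefore $-(k+1)b/2+O(1)$. Part (i) follows from R3 and \eqref{eq:interp}.

\subsection{The remaining case}
We now have $0<v(\alpha)<k+1$, and $a_p(f_0)\neq0$ if $f$ is $p$-old. Let $V_f$ be the restriction to $G_{\Qp}$ of Deligne's representation. It is semistable, the filtration on $\bD_{\rm st}(V_f)$ has jumps $0$ and $k+1$, and Frobenius has slopes $v(\alpha)$ and $k+1-v(\alpha)$. Put $V=V_f^*$.

The $\alpha$-eigenline defines a rank one submodule of $\Drig(V_f)$, which is saturated because $v(\alpha)<k+1$. Dually, we obtain a surjection $\pr:\Drig(V)\to\CR e_\alpha$. Kato's explicit reciprocity law shows that the localization $z\in H^1_\Iw(\Qp,V)$ of a suitably normalized Beilinson--Kato element satisfies
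\[
L(z)=L_p(f).
\]
See \cite[Theorem~16.6]{Ka}; for formulations in terms of $(\varphi,\Gamma)$-modules, see \cite[\S4]{Co1} and \cite[Theorem~A(ii)]{BB}. By \eqref{eq:rohrlich}, this function is nonzero on $\delta$.

\begin{lemma}
The restriction of $V$ to $G'=\Gal(\overline{\mathbb Q}_p/\Qp^{\rm ab})$ is absolutely irreducible.
\end{lemma}

\begin{proof}
We may enlarge $E$. A weakly admissible line in $\bD_{\rm st}(V_f)$ would have slope $0$ or $k+1$. Hence $V$ is absolutely irreducible, and its restriction to the normal subgroup $G'$ is semisimple.

Suppose that this restriction is reducible. The trace zero part of $\mathrm{End}_{G'}(V)$ is then nonzero, and the abelian group $G_{\Qp}/G'$ has an eigenvector in it. This gives an isomorphism $V\simeq V\otimes\epsilon$ for some character $\epsilon$. We have $\epsilon\neq1$ by Schur's lemma, and $\epsilon^2=1$ by taking determinants.

The character $\epsilon$ occurs in $\mathrm{End}(V)$, so it is semistable and hence unramified. It follows that Frobenius has trace zero on $\bD_{\rm st}(V_f)$. But this trace is $a_p(f_0)$ if $f$ is $p$-old and $(1+p)\alpha$ if $f$ is $p$-new. In both cases it is nonzero, a contradiction.
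\end{proof}

Theorem~\ref{thmB} now applies, and together with \eqref{eq:interp} it gives part (i). This completes the proof of Theorem~\ref{thmA}. \qed

\end{document}
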